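# Continuous symmetry breaking in a random field: the sharp Imry–Ma threshold for long-range O(n) models in one and two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the random-field XY, Heisenberg and O(n) models on $\mathbb Z^d$ with couplings $|x-y|^{-\alpha}$ have long-range order at low temperature and weak disorder whenever $d<\alpha<\min(d+1,3d/2)$. For $d=1,2$ this is the exact range in which order is possible. The proof applies to every compact symmetry group. It uses no contours, correlation inequalities or reflection positivity.

## 1. Introduction

### 1.1 Previous results

The random-field O(n) model has spins $\sigma_x\in S^{n-1}$ and Hamiltonian
$$H(\sigma)=-\sum_{\{x,y\}}J(x-y)\,\sigma_x\cdot\sigma_y-\varepsilon\sum_x h_x\cdot\sigma_x ,$$
where the $h_x$ are independent standard Gaussian vectors. Imry and Ma [IM] predicted that order survives weak disorder when the cost of turning the spins in a box of side $r$ exceeds $r^{d/2}$. For $J(z)=|z|^{-\alpha}$ and $d=1,2$, this gives the threshold $\alpha=3d/2$.

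*Absence of order* was proved by Aizenman and Wehr [AW]. Their results cover short-range models in $d\le2$, or $d\le4$ with continuous symmetry, and long-range models in $d\le 2$ with $\alpha>3d/2$ (and with $\alpha=3/2$ when $d=1$). See [DHP] for quantitative short-range versions.

*Existence of order* is known for discrete symmetries.

- For the nearest-neighbour Ising model in $d\ge3$ it is due to Imbrie [I] and Bricmont–Kupiainen [BK]. Ding and Zhuang [DZ] gave a short proof, later extended to other models satisfying a Peierls condition [CZLZ].
- For the long-range Ising model, Cassandro, Orlandi and Picco [COP] treated part of the range in $d=1$. Maia's thesis [M] and Affonso–Bissacot–Maia [ABM] treated $d\ge3$. Ding, Huang and Maia [DHM] completed the picture, proving order for $1<\alpha<3/2$ when $d=1$ and $2<\alpha\le3$ when $d=2$.
- The long-range Potts model in $d\ge3$ is treated in [ABFW].

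To my knowledge, no spin model on $\mathbb Z^d$ has been shown to break a continuous rotation symmetry in an isotropic random field. There is no Peierls condition, and the disorder destroys the reflection positivity used for the pure models [FILS]. The closest results concern:

- bond disorder on the Nishimori line [GS];
- fields along a single axis, which leave a discrete symmetry to be broken [C];
- localization of harmonic surfaces in periodic random environments [DEHP], which relies on an exact shift identity for quadratic energies.

### 1.2 Results

Write $\alpha=d+s$. We use $|\cdot|$ for the sup norm on $\mathbb Z^d$ and the Euclidean norm on $\mathbb R^n$. The model has three ingredients.

**Couplings.** $J$ is even, $J(0)=0$, and for $z\ne0$ and $|z-z'|=1$,
$$c|z|^{-d-s}\le J(z)\le C|z|^{-d-s},\qquad |J(z)-J(z')|\le C|z|^{-d-s-1}.\tag{1}$$
This includes $\|z\|^{-d-s}$ for any norm.

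**Spins.** $G$ is a closed subgroup of $O(n)$. The spins take values in a $G$-orbit $M\subset S^{n-1}$, equipped with its invariant probability measure.

**Disorder.** The $V_x$ are i.i.d. random continuous functions on $M$. We assume that $V_x\circ g$ has the law of $V_x$ for every $g\in G$, and that $\mathbb E\exp(c\|V_x\|_\infty^2)<\infty$ for some $c>0$.

The main example is $M=S^{n-1}$, $G=O(n)$, $V_x(\sigma)=h_x\cdot\sigma$. Random-anisotropy magnets, and nematic, Potts and clock models in random fields, are also included.

Identify functions on $\mathbb T_L=(\mathbb Z/L\mathbb Z)^d$ with periodic functions on $\mathbb Z^d$. Let $\langle\cdot\rangle$ be the Gibbs state at inverse temperature $\beta$ for
$$\mathcal E_L^J(\sigma)-\varepsilon\sum_{x\in\mathbb T_L}V_x(\sigma_x),\qquad \mathcal E_L^J(\sigma)=\frac14\sum_{x\in\mathbb T_L}\sum_{z\in\mathbb Z^d}J(z)|\sigma_x-\sigma_{x+z}|^2.\tag{2}$$

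**Theorem 1.** Let $d\ge1$ and $0<s<\min(1,d/2)$. There are $C$ and $L_0$ such that for all $\beta>0$, all $\varepsilon\ge0$, all $L=2^k\ge L_0$ and all $x,y\in\mathbb T_L$,
$$\mathbb E\langle\sigma_x\cdot\sigma_y\rangle\ \ge\ 1-C(\beta^{-1}+\varepsilon).$$

Let $Z_L(\mu)$ be the partition function after adding $-\mu\,\omega\cdot\sum_x\sigma_x$ to (2), where $\omega\in M$. It is standard that $(\beta L^d)^{-1}\log Z_L(\mu)$ converges in $L^1(\mathbb P)$ to a deterministic convex function $p(\mu)$. By symmetry, $p$ does not depend on $\omega$. The spontaneous magnetization is $m^*=p'(0+)$.

**Corollary 2.** Under the same assumptions, $m^*\ge1-C(\beta^{-1}+\varepsilon)$. If $|M|>1$ and $\beta^{-1}+\varepsilon$ is small, there is almost surely more than one infinite-volume Gibbs measure. For the O(n) model with $n\ge2$, there are almost surely uncountably many extremal ones.

**Theorem 3.** Consider the Gaussian random-field O(n) model with $n\ge2$, $d\in\{1,2\}$ and $\alpha>d$. Then $m^*>0$ for some $\beta,\varepsilon\in(0,\infty)$ if and only if $\alpha<3d/2$.

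In particular, at $d=2$ and $\alpha=3$, continuous spins do not order, although Ising spins do [DHM].

Theorem 1 and Corollary 2 are the new results. The "only if" part of Theorem 3 follows the method of [AW] and is included to cover the endpoints. For continuous spins in $d\ge3$, I do not prove order when $\alpha\ge d+1$. In particular, the nearest-neighbour problem in $d\ge5$ is not settled here.

### 1.3 Method

We compare two free energies on a cube of side $r$. One has periodic boundary conditions and weakened long bonds. The other has a boundary term favouring a fixed direction. We show by induction on $r$ that their difference is at most $\delta r^{d-s}$.

Let $w$ be the deviation of the spins from their mean direction on a torus. The bound at smaller scales implies that $\|w\|_2$ is small and that, up to a small error, $\|w\|_4^4$ is much smaller than $\|w\|_2^2$. Rotation invariance gives the opposite inequality $\|w\|_2^2\le C\|w\|_4^4$, again up to a small error. Together these bound $\|w\|_2^2$ by the errors alone, which closes the induction.

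Several ideas are borrowed.

- Transforming the disorder together with the spins, and then using concentration, comes from [DZ] and [DEHP].
- Tracking a gap between two free energies is modelled on quantitative homogenization [AKM].
- The stopping-time argument is in the style of Gehring [G].
- Lemma 7 is a lattice analogue of the commutator estimates in [KPV].

## 2. Conventions and a concentration lemma

Until Section 6, assume $0<s<\min(1,d/2)$ and $\eta:=\beta^{-1}+\varepsilon\le1$. The lengths $L,r,\rho,\ell$ range over $\{1,2,4,\dots\}$. An $r$-cube is any lattice translate of $[0,r)^d$. Norms on the torus are normalized: $\|f\|_p^p=L^{-d}\sum_x|f(x)|^p$. We write $\mathbf P,\mathbf E$ for the joint law of the disorder and the spins.

We will choose three parameters: a large power of four $K$, and small $t,\delta>0$. Constants $c,C,C_1,\dots$ depend only on the model. Constants $C_*$ may also depend on $K,t,\delta$. No constant depends on $L$, $\beta$ or $\varepsilon$.

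For an $r$-cube $Q$, put $b_Q(x)=\sum_{y\notin Q}J(x-y)$. Since $s<1$,
$$\sum_{x\in Q}b_Q(x)\le r^d\sum_zJ(z)\min(1,d|z|/r)\le C_0r^{d-s}.\tag{3}$$

Let $\chi(u)=\min(1,(2u-1)_+)$, and define the weakened couplings
$$J^r(z)=J(z)\bigl(1-\tfrac12\chi(K|z|/r)\bigr).$$
Thus $J^r=J$ for $|z|\le r/(2K)$, and $J^r=J/2$ for $|z|\ge r/K$. These kernels satisfy (1) with constants independent of $r$ and $K$.

In Sections 3–5, the model on $\mathbb T_L$ is (2) with $J$ replaced by a kernel $I$, which may be either $J$ or $J^L$.

Let $\bar\sigma$ be the mean spin on $\mathbb T_L$. Choose $\omega(\sigma)\in M$ maximizing $\omega\cdot\bar\sigma$, as a measurable function of $\bar\sigma$. Put
$$w_x=\sigma_x-\omega(\sigma),\qquad D=\|w\|_2^2=\min_{\omega\in M}\|\sigma-\omega\|_2^2 .$$
By translation invariance, $\mathbf E|w_x|^2=\mathbf ED$ for every $x$.

**Lemma 4.** Let $\Lambda\subset\mathbb T_L$. Suppose that $\Delta=\Delta(V)$ satisfies $\mathbb E[\Delta\mid V_{\Lambda^c}]=0$ and
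$$|\Delta(V)-\Delta(V')|\le2\varepsilon\sum_x\|V_x-V'_x\|_\infty .$$
If $\langle e^{\beta Y}\rangle\le e^{\beta\Delta}$, then for $v>0$,
$$\mathbf P(Y\ge v)\le e^{-\beta v/2}+\exp\bigl(-cv^2/(\varepsilon^2|\Lambda|)\bigr).$$

*Proof.* Condition on $V_{\Lambda^c}$ and reveal the $V_x$, $x\in\Lambda$, one at a time. The martingale increment of $\Delta$ at $x$ is bounded in absolute value by $2\varepsilon(\|V_x\|_\infty+\mathbb E\|V_x\|_\infty)$. It is therefore conditionally sub-Gaussian with variance parameter $C\varepsilon^2$. Chernoff's bound shows that $\mathbb P(\Delta>v/2)$ is at most the second term. When $\Delta\le v/2$, Markov's inequality gives $\langle 1_{Y\ge v}\rangle\le e^{-\beta v/2}$. ∎

The Lipschitz hypothesis will always hold, because $\beta^{-1}$ times the logarithm of a partition function changes by at most $\varepsilon\sum_x\|V_x-V'_x\|_\infty$.

Let $q_r$ be the bound in Lemma 4 for $v=\delta r^{d-s}/2$ and $|\Lambda|=r^d$. Since $2s<d$,
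$$q_r=e^{-\beta\delta r^{d-s}/4}+e^{-c\delta^2r^{d-2s}/(4\varepsilon^2)}\qquad\text{satisfies}\qquad \sum_r r^dq_r\le C_*\eta.\tag{4}$$

## 3. An inequality from rotation invariance

**Proposition 5.** There is a random variable $N\ge0$ with $\mathbf EN\le C\eta$ such that
$$D\le C_1\|w\|_4^4+N.$$

Define
$$\mathcal Lf(x)=\sum_zI(z)\bigl(f(x)-f(x+z)\bigr),\qquad P_rf(x)=r^{-d}\sum_{y\in x+[0,r)^d}f(y),$$
and the norm
$$[f]=\Bigl(\sum_{r\le L}r^{2s}\|P_rf\|_2^2\Bigr)^{1/2}.$$
Fix $A$ in the Lie algebra $\mathfrak g$ of $G$, with operator norm at most one. The matrix $A$ is skew-symmetric. The torque at $x$ is $\tau(x)=A\sigma_x\cdot\mathcal L\sigma(x)$.

**Lemma 6.** $\mathbf E\,[\tau]^2\le C\eta$.

*Proof.* Let $Q$ be an $r$-cube, $X=\sum_{x\in Q}\tau(x)$ and $\kappa=C_0r^{d-s}$. Obtain $\sigma^\lambda$ by applying $e^{-\lambda A}$ to the spins in $Q$.

Since $\mathcal E^I_L=\frac12\sum_x\sigma_x\cdot\mathcal L\sigma(x)$, the function $\lambda\mapsto\mathcal E_L^I(\sigma^\lambda)$ has derivative $-X$ at zero. Only bonds leaving $Q$ change, so by (3) its second derivative is at most $\kappa$. Hence
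$$\mathcal E^I_L(\sigma^\lambda)\le\mathcal E^I_L(\sigma)-\lambda X+\kappa\lambda^2/2 .$$

Obtain $V^\lambda$ by replacing $V_x$ with $V_x\circ e^{\lambda A}$ for $x\in Q$. Then $V_x^\lambda(\sigma_x^\lambda)=V_x(\sigma_x)$. A change of variables in the partition function gives
$$\bigl\langle e^{\beta(\lambda X-\kappa\lambda^2/2)}\bigr\rangle\le Z(V^\lambda)/Z(V).$$
Conditionally on $V_{Q^c}$, the fields $V^\lambda$ and $V$ have the same law. Lemma 4, with $\Lambda=Q$ and $\lambda=\pm\sqrt{2v/\kappa}$, yields
$$\mathbf P(X^2\ge2\kappa v)\le2e^{-\beta v/2}+2e^{-cv^2/(\varepsilon^2r^d)}.$$
Integrating in $v$ gives $\mathbf EX^2\le Cr^{d-s}(\beta^{-1}+\varepsilon r^{d/2})$. Therefore
$$\mathbf E\,[\tau]^2\le C\sum_r\bigl(\beta^{-1}r^{s-d}+\varepsilon r^{s-d/2}\bigr)\le C\eta.\qquad∎$$

**Lemma 7.** For every $w:\mathbb T_L\to\mathbb R^n$, we have $[Aw\cdot\mathcal Lw]\le C\|w\|_4^2$.

*Proof.* **Step 1: martingale decomposition.** An $\ell$-cell is a cube $\ell k+[0,\ell)^d$ with $k\in\mathbb Z^d$. Let $w^\ell$ be the average of $w$ over each $\ell$-cell, and let $g_\ell=w^\ell-w^{2\ell}$ for $\ell<L$. Let $\mathcal M$ be the Hardy–Littlewood maximal function of $|w|^2$, and put
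$$a_\ell^2=L^{-d}\sum_x\mathcal M(x)|g_\ell(x)|^2 .$$
The maximal inequality in $L^2$ and Burkholder's square-function inequality in $L^4$ give
$$\sum_\ell a_\ell^2\le\|\mathcal M\|_2\,\Bigl\|\sum_\ell|g_\ell|^2\Bigr\|_2\le C\|w\|_4^4.\tag{5}$$

Since $w^L$ is constant and $A$ is skew, $Aw_x\cdot w_y=\sum_{\ell<L}\Phi_\ell(x,y)$, where
$$\Phi_\ell(x,y)=Aw^\ell_x\cdot w^\ell_y-Aw^{2\ell}_x\cdot w^{2\ell}_y=Ag_\ell(x)\cdot w^\ell_y+Aw_x^{2\ell}\cdot g_\ell(y).$$
The function $\Phi_\ell$ is antisymmetric. It vanishes when $x$ and $y$ lie in the same $\ell$-cell, and it sums to zero over every product of two $2\ell$-cells.

We claim that for $R\ge1$,
$$\operatorname*{avg}_{|z|\le R}\|\Phi_\ell(\cdot,\cdot+z)\|_2^2\le C\min(1,R/\ell)\,a_\ell^2.\tag{6}$$
Use the second formula for $\Phi_\ell$. In each of its two terms, take the argument of $g_\ell$ as the base point $x$.

If $R\ge\ell$, the averages of $|w^\ell|^2$ and $|w^{2\ell}|^2$ over the ball of radius $R$ around $x$ are at most $C\mathcal M(x)$, and (6) follows.

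If $R<\ell$, fix an $\ell$-cell. On it $g_\ell$ is constant, and within distance $R$ of it both $|w^\ell|^2$ and $|w^{2\ell}|^2$ are at most $C\min_{\rm cell}\mathcal M$. Only a fraction at most $dR/\ell$ of its points leave it under a given shift by $\pm z$. This proves (6).

**Step 2: two bounds.** Using a piecewise linear dyadic partition of unity in $|z|$, write $I=\sum_\rho I_\rho$. Here $I_\rho$ is even, is supported in $|z|\le2\rho$, takes values in $[0,C\rho^{-d-s}]$, and has Lipschitz constant $C\rho^{-d-s-1}$. Then
$$Aw\cdot\mathcal Lw=-\sum_{\rho,\ell}F_{\rho,\ell},\qquad F_{\rho,\ell}(x)=\sum_yI_\rho(x-y)\Phi_\ell(x,y).$$
With $\varphi=r^{-d}1_{[0,r)^d}$ and $k(x,y)=\varphi(x)I_\rho(x-y)$, we have
$$P_rF_{\rho,\ell}(u)=\sum_{x,y}k(x,y)\,\Phi_\ell(u+x,u+y).\tag{7}$$

By antisymmetry, we may replace $\varphi(x)$ in (7) by $\frac12(\varphi(x)-\varphi(y))$. Also $\sum_x|\varphi(x)-\varphi(x+z)|\le C\min(1,|z|/r)$. Minkowski's inequality and (6) give
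$$\|P_rF_{\rho,\ell}\|_2\le C\rho^{-s}\min(1,\rho/r)\min(1,\rho/\ell)^{1/2}a_\ell.\tag{8}$$

The second bound is
$$\|P_rF_{\rho,\ell}\|_2\le C\rho^{-s}\frac{\ell}{\min(\rho,r)}\,a_\ell.\tag{9}$$
It follows from (8) if $\ell\ge\min(\rho,r)$. Otherwise, put
$$\tilde k(x,y)=\max\{|k(x',y')-k(x,y)|:\ |x'-x|,|y'-y|\le2\ell\}.$$
Since $\Phi_\ell$ sums to zero on products of $2\ell$-cells, the absolute value of (7) is at most $\sum_{x,y}\tilde k(x,y)|\Phi_\ell(u+x,u+y)|$. Moreover,
$$\sum_x\tilde k(x,x+z)\le C\rho^{-d-s}(\ell/r+\ell/\rho)\,1_{|z|\le6\rho}.$$
Minkowski's inequality and (6) now give (9).

**Step 3: summation.** Let $\gamma=\frac14\min(s,1-s)$. For $\ell\ge r$, use (8) with $\min(1,\rho/\ell)^{1/2}\le(\rho/\ell)^\gamma$:
$$r^s\sum_\rho\|P_rF_{\rho,\ell}\|_2\le Ca_\ell(r/\ell)^\gamma\sum_\rho(\rho/r)^{\gamma-s}\min(1,\rho/r)\le Ca_\ell(r/\ell)^\gamma .$$
For $\ell<r$, use the geometric mean of (8) and (9) with weights $1-\gamma$ and $\gamma$:
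$$r^s\sum_\rho\|P_rF_{\rho,\ell}\|_2\le Ca_\ell(\ell/r)^\gamma\sum_\rho(\rho/r)^{-s}\min(1,\rho/r)^{1-2\gamma}\le Ca_\ell(\ell/r)^\gamma .$$
Young's convolution inequality over the dyadic scales gives $[Aw\cdot\mathcal Lw]^2\le C\sum_\ell a_\ell^2$. Apply (5). ∎

*Proof of Proposition 5.* We first show that
$$\|f\|_2\le C[\mathcal Lf]\quad\text{whenever $f$ has mean zero.}\tag{10}$$
By (1), the symbol of $\mathcal L$ satisfies $\sum_zI(z)(1-\cos\xi\cdot z)\ge c|\xi|_\infty^s$ on $[-\pi,\pi]^d$. For each nonzero torus frequency $\xi$, there is $r\le L$ with $\pi/2<r|\xi|_\infty\le\pi$. For this $r$, the symbol of $P_r$ at $\xi$ has modulus at least $(2/\pi)^d$. Plancherel's identity gives (10).

Let $\omega=\omega(\sigma)$. Maximality of $\omega\cdot\bar\sigma$ gives $A\omega\cdot\bar\sigma=0$, so $A\omega\cdot w$ has mean zero. Since $\tau=\mathcal L(A\omega\cdot w)+Aw\cdot\mathcal Lw$, (10) and Lemma 7 give
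$$\|A\omega\cdot w\|_2^2\le C[\tau]^2+C\|w\|_4^4.\tag{11}$$

Let $A_1,\dots,A_j$ be a basis of $\mathfrak g$, empty if $G$ is finite. The orbit $M$ is a compact embedded submanifold, and the vectors $A_i\omega$ span its tangent space at $\omega$. The normal component of $w_x=\sigma_x-\omega$ has length at most $C|w_x|^2$. By compactness,
$$|w_x|^2\le C\sum_i(A_i\omega\cdot w_x)^2+C|w_x|^4 .$$
Average over $x$, and apply (11) and Lemma 6 to each $A_i$. ∎

## 4. The free-energy gap

For an $r$-cube $Q$ and $\omega\in M$, define
$$\mathcal E_Q=\frac14\sum_{x,y\in Q}J(x-y)|\sigma_x-\sigma_y|^2,\qquad \mathcal G_Q=\frac14\sum_{x,y\in Q}(J-J^r)(x-y)|\sigma_x-\sigma_y|^2,$$
$$\mathcal B_{Q,\omega}=\sum_{x\in Q}b_Q(x)|\sigma_x-\omega|^2 .$$
Let $\mathcal E_Q^{\rm per}$ be the energy $\mathcal E_r^{J^r}$ of the periodic extension of $\sigma|_Q$. Apply
$$|\sigma_x-\sigma_y|^2\le2|\sigma_x-\omega|^2+2|\sigma_y-\omega|^2\tag{12}$$
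to the bonds leaving $Q$. By periodicity, the two resulting sums are equal. Hence, for every $\sigma$ and $\omega$,
$$\mathcal E_Q-\mathcal G_Q\ \le\ \mathcal E_Q^{\rm per}\ \le\ \mathcal E_Q-\mathcal G_Q+\mathcal B_{Q,\omega}.\tag{13}$$

With $\mathcal V_Q=\varepsilon\sum_{x\in Q}V_x(\sigma_x)$, put
$$Z_Q=\int e^{-\beta(\mathcal E_Q^{\rm per}-\mathcal V_Q)}d\sigma_Q,\qquad W_{Q,\omega}=\int e^{-\beta(\mathcal E_Q+\mathcal B_{Q,\omega}-\mathcal V_Q)}d\sigma_Q .$$
The **gap** at scale $r$ is
$$\Gamma_r=\beta^{-1}\,\mathbb E\log(Z_Q/W_{Q,\omega}).$$
By symmetry, it depends neither on $\omega$ nor on the position of $Q$.

Throughout this section, assume that $L\ge2K^2$ and that
$$\Gamma_r\le\delta r^{d-s}\quad\text{for all }r<L.\tag{$\mathrm H_L$}$$

### 4.1 A preliminary bound

**Lemma 8.** If $K$ is large enough, then $\mathbf P(D>C_2K^2\delta)\le C_*\eta$.

*Proof.* Put $S(z)=\|\sigma-\sigma_{\cdot+z}\|_2^2$ and $U(u)=\sum_{|z|\ge u}J(z)S(z)$.

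Fix $r\le L/(2K)$, so that $I=J$ on bonds inside an $r$-cube. Let $\mathcal P$ be one of the $r^d$ translates of the standard tiling of $\mathbb T_L$ by $r$-cubes. Write
$$\mathcal E_L^I=\sum_{Q\in\mathcal P}\mathcal E_Q+\mathcal I_{\mathcal P}.$$
By (12), $\mathcal I_{\mathcal P}\le\sum_Q\mathcal B_{Q,\omega}$ for any fixed $\omega$. So the partition function of the torus is at least $\prod_QW_{Q,\omega}$.

Define
$$\mathcal B_Q=r^{-d}\sum_{y\in Q}\mathcal B_{Q,\sigma_y},\qquad Y_{\mathcal P}=\mathcal I_{\mathcal P}+\sum_{Q\in\mathcal P}(\mathcal G_Q-\mathcal B_Q).$$
By (13), $\mathcal E_L^I-Y_{\mathcal P}\ge\sum_Q\mathcal E_Q^{\rm per}$. Thus
$$\langle e^{\beta Y_{\mathcal P}}\rangle\le\prod_{Q\in\mathcal P}Z_Q/W_{Q,\omega}.$$

Let $\bar Y$ be the average of $Y_{\mathcal P}$ over the tilings. By Hölder's inequality, $\langle e^{\beta\bar Y}\rangle$ is at most the geometric mean of these products. Apply Lemma 4 to $\bar Y-(L/r)^d\Gamma_r$, with $\Lambda=\mathbb T_L$ and $v=\delta L^{d-s}/2$. With probability at least $1-q_L$,
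$$\bar Y\le2\delta r^{-s}L^d.\tag{14}$$

We now bound $\bar Y$ from below. Every bond of length at least $r/K$ has coupling at least $J/2$ in either $\mathcal I_{\mathcal P}$ or some $\mathcal G_Q$. Therefore
$$\mathcal I_{\mathcal P}+\sum_Q\mathcal G_Q\ge\tfrac18L^dU(r/K).$$
By (3),
$$\operatorname*{avg}_{\mathcal P}\sum_{Q\in\mathcal P}\mathcal B_Q\le CL^dr^{-d-s}\sum_{|z|<r}S(z)\le CL^d\bigl(U(r)-U(4r)\bigr).$$
The last step follows by averaging $S(z)\le2S(z')+2S(z+z')$ over $2r\le|z'|<3r$. So (14) implies
$$U(r/K)\le C_3\bigl(U(r)-U(4r)\bigr)+16\delta r^{-s}.$$

Let $r_0=L/(2K^2)$. Apply this to $r=4^ir_0$ for $0\le i<\log_4K$. For these values, $U(r/K)\ge U(r_0)$. Averaging over $i$ and telescoping gives
$$U(r_0)\le\frac{C_3}{\log_4K}U(r_0)+16\delta r_0^{-s}$$
with probability at least $1-q_L\log_4K\ge1-C_*\eta$. If $\log_4K\ge2C_3$, this gives $U(r_0)\le32\delta r_0^{-s}$.

Finally,
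$$U(r_0)\ge U(L)\ge cL^{-s}\operatorname*{avg}_{y\in\mathbb T_L}\|\sigma-\sigma_y\|_2^2\ge cL^{-s}D .$$
Since $(L/r_0)^s\le2K^2$, the lemma follows. ∎

### 4.2 A local energy inequality

Fix a finite set $M_0\subset M$ such that every $\omega\in M$ has some $\omega'\in M_0$ with $C_0|\omega-\omega'|^2\le\delta/8$. Put
$$\mathcal T_{Q,\omega}=\sum_{x\in Q,\ y\notin Q}J(x-y)\bigl(|\sigma_x-\omega|^2+|\sigma_y-\omega|^2\bigr).$$
By (3), for such $\omega,\omega'$,
$$\mathcal B_{Q,\omega'}\le2\mathcal B_{Q,\omega}+\tfrac14\delta r^{d-s},\qquad \mathcal T_{Q,\omega'}\le2\mathcal T_{Q,\omega}+\tfrac12\delta r^{d-s}.\tag{15}$$

Call an $r$-cube $Q$ with $r\le L/(2K)$ **good** if
$$\mathcal G_Q\le2\mathcal T_{Q,\omega}+2\delta r^{d-s}\quad\text{for every }\omega\in M,$$
and **bad** otherwise. Let $\Theta=L^{-d}\sum_{Q\text{ bad}}|Q|$, where the sum is over the bad cubes of the torus, of all sizes.

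**Lemma 9.** $\mathbf E\Theta\le C_*\eta$.

*Proof.* Fix an $r$-cube $Q$ with $r\le L/(2K)$, and fix $\omega\in M_0$. Write the terms of $\mathcal E_L^I$ that involve spins in $Q$ as $\mathcal E_Q+\mathcal I$. By (12),
$$0\le\mathcal I\le\mathcal B_{Q,\omega}+\mathcal X,\qquad \mathcal X=\sum_{x\in Q}\ \sum_{y\notin Q+L\mathbb Z^d}J(x-y)|\sigma_y-\omega|^2 .$$
The quantity $\mathcal X$ depends only on the torus spins outside $Q$, and $\mathcal B_{Q,\omega}+\mathcal X\le\mathcal T_{Q,\omega}$.

Condition on the spins outside $Q$. The conditional partition function is at least $e^{-\beta\mathcal X}W_{Q,\omega}$. By (13), the unnormalized conditional integral of $e^{\beta(\mathcal G_Q-\mathcal B_{Q,\omega}-\mathcal X)}$ is at most $e^{-\beta\mathcal X}Z_Q$. Consequently,
$$\bigl\langle e^{\beta(\mathcal G_Q-\mathcal T_{Q,\omega})}\bigr\rangle\le Z_Q/W_{Q,\omega}.$$
Lemma 4 and $(\mathrm H_L)$ give $\mathcal G_Q\le\mathcal T_{Q,\omega}+\frac32\delta r^{d-s}$ with probability at least $1-q_r$. A union bound over $M_0$ and (15) give $\mathbf P(Q\text{ bad})\le|M_0|q_r$. Now use (4). ∎

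### 4.3 The fourth moment

**Lemma 10.** If $\delta\le t$ and $D\le(16K)^{-d}t$, then
$$\|w\|_4^4\le\bigl(8(2K)^dt+C_4K^{-s}\bigr)D+16\,\Theta .$$

*Proof.* The argument is deterministic. Put $f=|w|^2\le4$, $\omega=\omega(\sigma)$, $t'=8(2K)^dt$ and $B(x,\ell)=\{y:|y-x|<\ell\}$.

**Step 1: covering.** For $x$ with $f(x)>t$, let $\ell(x)$ be the largest dyadic $\ell$ such that the average of $f$ over $B(x,\ell)$ exceeds $t$. The assumption on $D$ ensures that $\ell(x)$ exists and that $\ell(x)<L/(16K)$.

Choose points $x_1,x_2,\dots$ in the torus successively, and write $\ell_i=\ell(x_i)$. At each step, maximize $\ell(x)$ among the points of $\{f>t\}$ not covered by the earlier balls $B(x_i,2\ell_i)$. In the end these balls cover $\{f>t\}$, and the balls $B(x_i,\ell_i)$ are disjoint. Thus, with $r_i=8\ell_i\le L/(2K)$,
$$\sum_i t\,r_i^d\le8^dL^dD.\tag{16}$$

**Step 2: a cube with a small boundary term.** Fix $i$ and drop the index. At least $(r/2)^d$ of the $r$-cubes contain $B(x,2\ell)$, and all such cubes lie in $B(x,r)$. Choose one of them, $Q$, uniformly at random.

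The probability that $Q$ separates two sites $u,v$ is at most $C\min(1,|u-v|/r)$. So the coefficient of $f(u)$ in the average of $\mathcal T_{Q,\omega}$ is at most $Cr^{-s}$. If $|u-x|\ge2r$, the coefficient is also at most $Cr^d|u-x|^{-d-s}$.

By maximality of $\ell$, the average of $f$ over $B(x,2^kr)$ is at most $t$ for every $k\ge0$. Summing over dyadic annuli, the average of $\mathcal T_{Q,\omega}$ is at most $Ctr^{d-s}$. We may therefore fix $Q=Q_i\supset B(x,2\ell)$ with
$$\mathcal T_{Q,\omega}\le Ctr^{d-s},\qquad\sum_{u\in Q}f(u)\le t(2r)^d.\tag{17}$$

**Step 3: large values in $Q$.** If $r<K$, then (17) gives $f\le t'$ on $Q$.

Suppose instead that $r\ge K$ and that $Q$ is good. Then $\mathcal G_Q\le Ctr^{d-s}$. Put $\rho=r/K\le r/4$. By (17), at most $4t(2r)^d/t'=\rho^d/2$ sites of $Q$ have $f>t'/4$.

Every $u\in Q$ has at least $\rho^d$ sites $v\in Q$ with $\rho\le|u-v|<2\rho$. If $f(u)>t'$, at least $\rho^d/2$ of these satisfy $f(v)\le f(u)/4$, and hence $|\sigma_u-\sigma_v|^2\ge f(u)/4$. On these bonds, $J-J^r=J/2\ge c\rho^{-d-s}$. It follows that
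$$\sum_{u\in Q}f(u)1_{f(u)>t'}\le C\rho^s\mathcal G_Q\le CK^{-s}tr^d .$$

**Step 4: summation.** The cubes $Q_i$ cover $\{f>t'\}$, and the bad ones cover at most $L^d\Theta$ sites. Step 3 and (16) give
$$\|f1_{f>t'}\|_1\le CK^{-s}D+4\Theta .$$
The lemma follows from $f^2\le t'f+4f1_{f>t'}$. ∎

## 5. Proof of Theorem 1

The constants $C_1,\dots,C_4$ do not depend on $K$, $t$ or $\delta$. Choose these parameters in the following order.

1. Take $K$ large enough for Lemma 8, and with $C_1C_4K^{-s}\le\frac14$.
2. Take $t$ with $8C_1(2K)^dt\le\frac14$.
3. Take $\delta\le t$ with $C_2K^2\delta\le(16K)^{-d}t$.

We may assume that $\eta$ is small in terms of these parameters. For larger values of $\beta^{-1}+\varepsilon$, the theorem holds trivially after increasing $C$.

**The gap bound implies order.** Let $L\ge2K^2$, and assume $(\mathrm H_L)$. On the event $D\le C_2K^2\delta$, Proposition 5 and Lemma 10 give
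$$D\le\tfrac12D+16C_1\Theta+N.$$
Since $D\le4$ always, Lemmas 8 and 9 yield
$$\mathbf ED\le C_*\eta,\qquad\text{for both }I=J\text{ and }I=J^L.\tag{18}$$

**Order implies the next gap bound.** Take $I=J^L$ and $Q=[0,L)^d$. The partition function of the torus is then $Z_Q$.

Only bonds longer than $L/(2K)$ contribute to $\mathcal G_Q$, so (12) gives $\mathcal G_Q\le CK^sL^{d-s}D$. By (3) and translation invariance, $\mathbf E\,\mathcal B_{Q,\omega(\sigma)}\le C_0L^{d-s}\mathbf ED$.

For small $\eta$, (18) and Markov's inequality show that $\mathcal G_Q+2\mathcal B_{Q,\omega(\sigma)}\le\frac14\delta L^{d-s}$ with probability at least $\frac12$. By (15),
$$\mathbf P\bigl(\exists\,\omega\in M_0:\ \mathcal G_Q+\mathcal B_{Q,\omega}\le\tfrac12\delta L^{d-s}\bigr)\ge\tfrac12.\tag{19}$$

On the other hand, the first inequality in (13) gives, for each fixed $\omega$,
$$\bigl\langle e^{\beta(\Gamma_L-\mathcal G_Q-\mathcal B_{Q,\omega})}\bigr\rangle\le e^{\beta\Gamma_L}W_{Q,\omega}/Z_Q .$$
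The logarithm of the right side has mean zero. If $\Gamma_L>\delta L^{d-s}$, Lemma 4 would bound the probability in (19) by $|M_0|q_L\le C_*\eta$. This is impossible for small $\eta$. Hence $\Gamma_L\le\delta L^{d-s}$, so $(\mathrm H_{2L})$ holds. The required smallness of $\eta$ does not depend on $L$.

**Starting the induction.** Since $\mathcal E_Q^{\rm per}\ge0$,
$$\Gamma_r\le2\varepsilon r^d\,\mathbb E\|V_0\|_\infty-\beta^{-1}\log\int e^{-\beta(\mathcal E_Q+\mathcal B_{Q,\omega})}d\sigma_Q .$$
The function $\mathcal E_Q+\mathcal B_{Q,\omega}$ is continuous and vanishes at $\sigma\equiv\omega$, and $d\sigma_Q$ has full support. So for fixed $r$, the right side tends to zero as $\eta\to0$. There are finitely many $r<2K^2$, so $(\mathrm H_{2K^2})$ holds for small $\eta$.

By induction, (18) holds for every dyadic $L\ge L_0:=2K^2$. Take $I=J$ and use $1-\sigma_x\cdot\sigma_y\le|w_x|^2+|w_y|^2$. This proves Theorem 1. ∎

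## 6. Proofs of Corollary 2 and Theorem 3

*Proof of Corollary 2.* Let $M'$ be a finite $\zeta$-net of $M$, and let $\mu>0$. Since $\max_{\omega\in M}\omega\cdot\bar\sigma=1-D/2$, Jensen's inequality gives
$$\mu\bigl(1-\tfrac12\langle D\rangle-\zeta\bigr)\le\frac1{\beta L^d}\log\sum_{\omega\in M'}\bigl\langle e^{\beta\mu L^d\omega\cdot\bar\sigma}\bigr\rangle .$$
The right side converges in $L^1$ to $p(\mu)-p(0)$. Take expectations, use (18), and let $\zeta,\mu\downarrow0$. This gives the bound on $m^*$.

Let $\mathbf Q$ be a subsequential weak limit, along dyadic $L$, of the joint laws of the periodically extended pairs $(V,\sigma)$. It is translation invariant and $G$-invariant, and its $V$-marginal is $\mathbb P$. Since $J$ is summable, the finite-volume Gibbs kernels are jointly continuous in $(V,\sigma)$, and the periodization errors vanish uniformly. So the DLR equations pass to the limit, and $\mathbf Q(\cdot\mid V)$ is almost surely a Gibbs measure for $V$.

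By the ergodic theorem, the spatial average $m$ of the spins exists $\mathbf Q$-almost surely. Theorem 1 gives $\mathbf E_{\mathbf Q}|m|^2\ge1-C\eta$. The conditional law of $m$ given $V$ is a translation-invariant function of $V$. It therefore equals the unconditional law of $m$, which is $G$-invariant.

If $|M|>1$, the only $G$-fixed point of the convex hull of $M$ is its barycentre, which has norm less than one. So for small $\eta$, the law of $m$ is not a point mass. For the O(n) model with $n\ge2$, this law is not concentrated at $0$ and has no atoms elsewhere. Since $m$ is tail measurable, it is constant under each extremal component of $\mathbf Q(\cdot\mid V)$. Both remaining claims follow. ∎

*Proof of Theorem 3.* For $d\le2$ we have $\min(1,d/2)=d/2$, so Corollary 2 gives the "if" part.

Suppose now that $s\ge d/2$, and fix $\beta,\varepsilon>0$. Work on $\mathbb T_L$ with a uniform field $\mu\omega$, where $\mu>0$. Let $Q$ be an $r$-cube with $3r<L$, and put
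$$X=r^{-d}\sum_{x\in Q}\langle\omega\cdot\sigma_x\rangle .$$
Limits below are taken in the order $L\to\infty$, then $\mu\downarrow0$, then $r\to\infty$.

**Step 1: $X\to m^*$ in $L^2(\mathbb P)$.** Translation invariance and convexity give $\liminf_L\mathbb EX\ge m^*$.

For $\nu>0$, apply Jensen's inequality and replace the bonds leaving $Q$ by periodic ones, at an energy cost $o(r^d)$. This gives
$$\nu X\le\frac1{\beta r^d}\log\frac{Z_r(\mu+\nu)}{Z_r(\mu)}+o_r(1),$$
where $Z_r$ uses the disorder in $Q$. The right side converges in $L^1$ to $p(\nu)-p(0)$. Letting $\nu\downarrow0$ shows that $\mathbb E(X-m^*)_+\to0$. Together with the lower bound on $\mathbb EX$ and $|X|\le1$, this proves the claim.

**Step 2: reversing a local field is cheap.** Add a further field $\lambda\omega$ on $Q$, and let $F(\lambda)=\beta^{-1}\mathbb E\log Z$.

Let $A$ generate unit-speed rotation in a plane containing $\omega$. Choose $g:\mathbb T_L\to[0,\pi]$ that equals $\pi$ on $Q$, is supported on at most $(3r)^d$ sites, and has Lipschitz constant $C/r$. For $\sigma^\pm_x=e^{\pm g(x)A}\sigma_x$,
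$$\tfrac12\bigl(\mathcal E^J_L(\sigma^+)+\mathcal E^J_L(\sigma^-)\bigr)-\mathcal E^J_L(\sigma)\le Cr^d\sum_zJ(z)\min(1,|z|^2/r^2)\le Cr^{d/2}.$$
Insert this in the partition function, apply Cauchy–Schwarz, and change variables to $\sigma^\pm$. The law of the disorder is unchanged, $\lambda$ becomes $-\lambda$, and the uniform field changes on at most $(3r)^d$ sites. Hence
$$F(\lambda)-F(-\lambda)\le Cr^{d/2}+C\mu r^d.\tag{20}$$

**Step 3: conclusion.** Adding $\lambda\omega$ on $Q$ amounts to a shift of the Gaussian disorder. The density of this shift has second moment $e^{\lambda^2r^d/\varepsilon^2}$. Fix $a>0$. For $|\lambda|\le ar^{-d/2}$, Cauchy–Schwarz gives
$$r^{-d}F'(\lambda)\ge m^*-e^{a^2/(2\varepsilon^2)}\|X-m^*\|_{L^2(\mathbb P)}.$$
Integrate over this interval, compare with (20), and take the limits. By Step 1, we obtain $2am^*\le C$. Since $a$ is arbitrary and $m^*\ge0$ by symmetry, $m^*=0$. ∎
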